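\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\integers}{{\mathbb Z}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\hthree}{{\mathbb H}^3}
\newcommand{\chat}{\widehat{\cx}}
\newcommand{\del}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\qed}[1]{\nopagebreak\hfill{\tiny\fbox{\ref{#1}}}\par\medskip}
\newcommand{\cA}{{\cal A}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cW}{{\cal W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Where the space of Kleinian punctured torus groups is not locally connected}
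\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find the exact set of points at which the space of Kleinian punctured torus groups fails to be locally connected. For every surface whose Teichm\"uller space has complex dimension at least two, we show that the corresponding set is dense in the boundary of the deformation space.
\end{abstract}

\section{Introduction}
We decide, for every Kleinian punctured torus group, whether the deformation space $AH(\hat T)$ is locally connected at that group. Bromberg \cite{Br} proved that there are groups at which it is not. To describe all of them, write $\pi_1(\hat T)=\langle a,b\rangle$ and for $z\in\cx$ let $\sigma_z$ be the representation
$$\sigma_z(a)(\zeta)=z+\frac1\zeta,\qquad \sigma_z(b)(\zeta)=\zeta+2.$$
The (closed) {\em Maskit slice} $\cM$ is the set of $z$ in the upper half plane for which $\sigma_z$ is discrete and faithful. Let $\cE=\cx-\cM$. For $X\subset\cx$ put
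$$X_n=\{(n+1)u+nv \mid u,v\in X\},$$
and define
$$\cN=\bigcup_{n\ge1}\,(\cM_n\cap\cE_n).$$
Our main result, Theorem \ref{main}, is the following.
\begin{quote}
{\em $AH(\hat T)$ fails to be locally connected at $\rho$ if and only if, after a change of generators, $\rho=\sigma_z$ with $z\in\cN$.}
\end{quote}
The closure of $\cN$ is $\bigcup_{n\ge1}(\del\cM)_n$, and away from the corresponding groups $AH(\hat T)$ is locally a polyhedron. The criterion is easy to apply, and Corollary \ref{explicit} gives these examples.
\begin{center}
\begin{tabular}{|c|c|}\hline
$z\in\cM$ & locally connected at $\sigma_z$? \\\hline
$\Im z\le 15/4$ & yes\\
$z=iy$ with $2+2\sqrt3\le y<6$ & no\\
$6\le\Im z\le 25/4$ & yes\\
$\Im z\ge55$ & no\\\hline
\end{tabular}
\end{center}
So, modulo the Dehn twist $z\mapsto z+2$, local connectivity fails everywhere outside a compact subset of the Maskit slice.

The four-times punctured sphere has the same deformation space as $\hat T$. For every larger surface $S$ we show that {\em the points where $AH(S)$ is not locally connected are dense in the boundary} (Theorem \ref{dense}). They include an open and dense set of the geometrically finite groups with one accidental cusp. Together the two theorems identify, for every surface, the largest open subset of $AH(S)$ that is locally connected. For the larger surfaces we do not obtain a criterion that settles each individual point.

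Here is the earlier work that is closest to ours.
\begin{itemize}
\item Failure of local connectivity: Bromberg \cite{Br} built a local model for $AH(\hat T)$ along the interior of $\cM$. He used it to find an open set of parameters, contained in what we call $\cM_1\cap\cE_1$, where local connectivity fails. He also remarked that there are self-bumping points where it holds. Magid \cite{Magid} found points of non-local connectivity for all closed surfaces, and Ito \cite{Ito2} found a linear slice of $AH(\hat T)$ that is not locally connected.

\item Self-bumping: McMullen \cite{McM} used the wrapping construction of Anderson and Canary \cite{AC} to show that quasifuchsian space self-bumps. Ito \cite{Ito} determined all convergent sequences of punctured torus groups, and with them all self-bumping points of $AH(\hat T)$.

\item Local connectivity: Brock, Bromberg, Canary and Minsky \cite{BBCM} proved that $AH(S)$ is locally connected at groups without accidental parabolics and at quasiconformally rigid groups. See also \cite{BBCLM}.
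\end{itemize}

The proof of the main theorem starts from Bromberg's model and Ito's convergence theorem. The model is a union of sheets indexed by a wrapping number $n$. Over a parameter $z$, the $n$th sheet is the intersection of two rescaled copies of $\cM$, one of them upside down. If these copies fail to cover the plane, then a path separates the intersection into bounded pieces, and these destroy local connectivity as they do in \cite{Br}. If they cover the plane, then the intersection is connected because the plane is unicoherent. This dichotomy needs no information about the fine structure of $\del\cM$.

For larger surfaces we again look for bounded pieces of a one-dimensional slice, following the strategy of \cite{Br,BrNotes}, but we produce them without wrapping. At a point of the slice where two more curves are parabolic, each curve becomes elliptic along an arc. We show that the two arcs generically have different directions. A small perturbation makes them cross, and they then cut off a piece of the slice.

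\section{Preliminaries}
When we prove that a space is locally connected at a point, we will find a basis of open, path connected neighborhoods. When we prove that it is not, we will show that every small neighborhood has infinitely many components. Our results therefore hold for each of the usual definitions. We write $T_t$ for the translation $\zeta\mapsto\zeta+t$.

\subsection{Deformation spaces}
Let $S$ be an oriented hyperbolic surface of finite type, and let $d(S)$ be the complex dimension of its Teichm\"uller space. A {\em curve} is an essential, non-peripheral simple closed curve, taken up to isotopy. Let $R(S)$ be the space of conjugacy classes of irreducible representations $\pi_1(S)\to PSL_2\cx$ that are parabolic on the punctures. The discrete, faithful classes form a closed subset $AH(S)$, near which $R(S)$ is a complex manifold of dimension $2d(S)$.

For a pared 3-manifold $(N,\cP)$ we define $R(N,\cP)$ and $AH(N,\cP)$ in the same way, requiring parabolics along $\cP$. Let $MP(N,\cP)$ be the set of geometrically finite points of $AH(N,\cP)$ with no further parabolics. We always have $\del N\neq\cP$.

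\begin{theorem}\label{interior}
\begin{enumerate}
\item {\em (Marden \cite{Marden}, Sullivan \cite{Sul})} The interior of $AH(N,\cP)$ in $R(N,\cP)$ is $MP(N,\cP)$.
\item {\em (The density theorem \cite{BCM,NS,Oh})} $MP(N,\cP)$ is dense in $AH(N,\cP)$.
\item {\em (Canary--Hersonsky \cite{CH})} Geometrically finite groups are dense in the boundary of quasifuchsian space.
\end{enumerate}
\end{theorem}

We use hyperbolic Dehn filling in the following form. See \cite{BO,Comar} and \cite[Theorem 2.5]{Br}.

\begin{theorem}\label{filling}
Let $\Gamma$ be a torsion-free, geometrically finite Kleinian group, and let $\langle b,c\rangle$ be a maximal parabolic subgroup of rank two. For large $k$ there are homomorphisms $\beta_k:\Gamma\to PSL_2\cx$ with discrete image and with kernel normally generated by $cb^{-k}$. They keep the other cusps parabolic and converge to the inclusion.
\end{theorem}

\subsection{Punctured torus groups}
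Every automorphism of $\langle a,b\rangle$ acts on $AH(\hat T)$ by a homeomorphism, which we call a {\em change of generators}. Let $\gamma$ be the curve represented by $b$. The Dehn twist $\tau$ about $\gamma$ acts by $(\tau\rho)(a)=\rho(ba)$ and $(\tau\rho)(b)=\rho(b)$, so $\tau\sigma_z=\sigma_{z+2}$. The changes of generators that preserve $\gamma$ act on the $\sigma_z$ by the maps $z\mapsto\pm z+2k$. The set $\cM$ is closed, and it is invariant under $z\mapsto z+2$ and $z\mapsto-\bar z$.

Let $\bar\cT$ be the Thurston compactification of the Teichm\"uller space of $\hat T$. We identify it with the closed upper half plane together with $\gamma=\infty$, so that curves are the rational boundary points. Let $\Delta$ be the diagonal of $\del\bar\cT\times\del\bar\cT$.

\begin{theorem}[Minsky \cite{Minsky}]\label{minsky}
End invariants define a continuous, equivariant bijection $\nu:\bar\cT\times\bar\cT-\Delta\to AH(\hat T)$. The maps $\nu(\cdot,\gamma)$ and $\nu(\gamma,\cdot)$ are homeomorphisms from $\bar\cT-\{\gamma\}$ onto $\{\sigma_z\mid z\in\cM\}$ and $\{\sigma_{-z}\mid z\in\cM\}$, respectively.
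\end{theorem}

In particular $\cM\cup\{\infty\}$ is a closed Jordan disk in $\chat$. So $\cE$ is connected, and $\del\cM$ is a properly embedded line invariant under $T_2$.

\begin{theorem}[Ito \cite{Ito}]\label{ito}
Suppose that $(x_j,y_j)\to(\xi,\xi)\in\Delta$ and that $\nu(x_j,y_j)$ converges. Then $\xi$ is a curve. If $\xi=\gamma$ then, along a subsequence, there are integers $k_j$, $l_j$ and $p$ such that $\tau^{k_j}x_j$ and $\tau^{l_j}y_j$ converge in $\bar\cT-\{\gamma\}$ and $(p+1)k_j-pl_j$ is constant.
\end{theorem}

The first assertion is due to Ohshika and is quoted in Section 4 of \cite{Ito}. The second is contained in Theorem 1.1 of \cite{Ito}.

For $n\ge0$ let
$$\cA_n=\{(z,w)\in\cx^2\mid z-nw\in\cM \mbox{ and } (n+1)w-z\in\cM\}.$$
Let $\cA\subset\cx\times\chat$ be the union of $\cM\times\{\infty\}$ and all the $\cA_n$. Proposition 4.7 and Theorem 4.13 of \cite{Br} combine to give the following.

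\begin{theorem}[Bromberg \cite{Br}]\label{model}
If $z$ is in the interior of $\cM$, there is a homeomorphism from a neighborhood of $(z,\infty)$ in $\cA$ to a neighborhood of $\sigma_z$ in $AH(\hat T)$ that takes $(z,\infty)$ to $\sigma_z$.
\end{theorem}

\section{The model space}
In this section we find the points $(z,\infty)$ at which $\cA$ is locally connected.

\subsection{The height of the Maskit slice}
Let $h$ be the minimum of $\Im z$ on $\cM$. The first two parts of the next lemma are classical.

\begin{lemma}\label{maskit}
\begin{enumerate}
\item $\cM$ contains every point of the upper half plane at distance at least $2$ from $2\integers$. In particular it contains $\{\Im z\ge2\}$, and the points $1+s+iy$ with $-1\le s\le1$ and $y\ge\sqrt3+|s|/\sqrt3$.
\item $iy\in\cE$ for all real $y<2$.
\item $5/4<h\le\sqrt3$.
\end{enumerate}
\end{lemma}

{\bf Proof.} We write $a$ and $b$ for their images under $\sigma_z$.

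(1) The map $a$ takes the exterior of the unit circle about $0$ to the interior of the unit circle about $z$. The open unit disks about the points of $2\integers$ and $z+2\integers$ are pairwise disjoint, so Klein's combination theorem applies. For the last assertion, $(1-|s|)^2+(\sqrt3+|s|/\sqrt3)^2\ge4$.

(2) If $0<y<2$ then $a$ is elliptic.

(3) The upper bound follows from (1). For the lower bound let $z=x+iy\in\cM$. By symmetry we may assume $0\le x\le1$.

If $z$ is an interior point of $\cM$, the lower half plane $H$ is a component of the domain of discontinuity, with stabilizer $\langle b,a^{-1}ba\rangle$ (see \cite{KS}). The distinct components $a^{-1}H$ and $a^2H$ are the disks with diameters $[0,i/y]$ and $[z-i/y,z]$. Hence $|z-i/y|\ge1/y$, which says that $|z|^2\ge2$. By continuity this holds on all of $\cM$.

The involution $\iota(\zeta)=z-\zeta$ conjugates $a$ and $b$ to their inverses, so $\langle a,b,\iota\rangle$ is discrete. It contains the parabolic $k=b\iota a:\zeta\mapsto2-1/\zeta$, and
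$$\tr[k,a^2b^{-1}]-2=(z^2-2z+2)^2.$$
By Shimizu's lemma this number is zero or has modulus at least one. Since $\cM$ is connected, the second alternative always holds.

Suppose that $y\le5/4$. From $|z|^2\ge2$ we get $y\ge1$ and $x^2\ge7/16$, so $(1-x)^2<1/8$. Then
$$|z^2-2z+2|^2=\left((1-x)^2+(y-1)^2\right)\left((1-x)^2+(y+1)^2\right)<\frac3{16}\cdot\frac{83}{16}<1,$$
a contradiction. \qed{maskit}

It follows that
\begin{equation}\label{heights}
\cM_n\subset\{\Im z\ge(2n+1)h\},\qquad \cE_n\subset\{\Im z<4n+2\}.
\end{equation}
In particular $\cM_n$ lies in the interior of $\cM$ when $n\ge1$.

\subsection{Fibers}
The linear change of coordinates
\begin{equation}\label{coords}
u=z-nw,\quad v=(n+1)w-z;\qquad z=(n+1)u+nv,\quad w=u+v
\end{equation}
identifies $\cA_n$ with $\cM\times\cM$. So $\cA_n$ is closed in $\cx^2$ and locally path connected. It is invariant under $w\mapsto w+2$. On $\cA_n$ we have $n<\Im z/\Im w<n+1$, so the $\cA_n$ are disjoint. By (\ref{heights}), only finitely many of them have points over a given bounded set of $z$.

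Let $F_n(z)=\{w\mid(z,w)\in\cA_n\}$. Then $F_0(z)=z+\cM$ for $z\in\cM$. For $n\ge1$,
$$F_n(z)=A_n(z)\cap B_n(z),\quad\mbox{where}\quad A_n(z)=\frac{z+\cM}{n+1},\quad B_n(z)=\frac{z-\cM}{n}.$$
This set lies in the strip $0<\Im w<\Im z$, and by (\ref{coords}) it is non-empty exactly when $z\in\cM_n$. The part of $\cA_n$ over a compact set of $z$ is therefore compact modulo $w\mapsto w+2$. It follows that $\cM_n$ and $(\del\cM)_n$ are closed.

\begin{lemma}\label{dichotomy}
Let $z\in\cM$ and $n\ge1$.
\begin{enumerate}
\item If $z\in\cE_n$, there is a path from $\reals$ to the line $\Im w=\Im z+1$ that misses $F_n(z)$.
\item If $z\notin\cE_n$, then $F_n(z)$ is connected and contains $\del A_n(z)$ and $\del B_n(z)$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Write $A=A_n(z)$ and $B=B_n(z)$. By (\ref{coords}), $z\in\cE_n$ if and only if $A\cup B\ne\cx$.

The open sets $\cx-A$ and $\cx-B$ are connected. The first contains $\reals$ and the second contains the line $\Im w=\Im z+1$. If they meet then their union, which is $\cx-F_n(z)$, is path connected. This proves (1).

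If they do not meet, the plane is the union of the closed, connected sets $A$ and $B$. The plane is unicoherent, so $A\cap B$ is connected. Also $\del A\subset\overline{\cx-A}\subset B$, and in the same way $\del B\subset A$. \qed{dichotomy}

\subsection{Local connectivity at infinity}

\begin{prop}\label{bad}
If $z\in\cN$, every sufficiently small neighborhood of $(z,\infty)$ in $\cA$ has infinitely many components.
\end{prop}

{\bf Proof.} Suppose that $z\in\cM_n\cap\cE_n$, and let $J$ be the path given by Lemma \ref{dichotomy}. Since $\cA_n$ is closed, there is an $\epsilon\in(0,1)$ such that $F_n(z')$ misses $J$, and hence $J+2\integers$, whenever $|z'-z|<\epsilon$. These fibers lie in the strip $0<\Im w<\Im z+1$. A path in this strip of large enough horizontal extent must cross a translate of $J$. So each component $\Omega$ of the complement of $J+2\integers$ in the strip is bounded.

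Let $U=\{(z',w)\in\cA\mid|z'-z|<\epsilon\}$. For each such $\Omega$, the set $\{(z',w)\in U\cap\cA_n\mid w\in\Omega\}$ is open and closed in $U$. Choose $w\in F_n(z)$. The points $(z,w+2k)$ converge to $(z,\infty)$. Each lies in one of these open and closed sets, and each set contains only finitely many of them. So any neighborhood of $(z,\infty)$ inside $U$ has infinitely many components. \qed{bad}

For the converse, the nearby fibers may well be disconnected. We join their points to the fiber over $z$, using the local connectivity of $\cA_n$.

\begin{prop}\label{good}
If $z$ is in the interior of $\cM$ and $z\notin\cN$, then $(z,\infty)$ has a basis of open, path connected neighborhoods in $\cA$.
\end{prop}

{\bf Proof.} Let $U(\epsilon,R)$ be the set of $(z',w)\in\cA$ with $|z'-z|<\epsilon$ and $R<|w|\le\infty$. Fix $U=U(\epsilon,R)$, where the $\epsilon$-disk about $z$ lies in $\cM$. We claim that there is a $U'=U(\epsilon',R')\subset U$ with the following property. Every point of $U'$ with $w\ne\infty$ is joined to $(z,\infty)$ by a path in $U$ along which $w$ is finite except at the endpoint. Only finitely many $\cA_n$ meet $U$, so we can treat them one at a time.

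Suppose that $n=0$. Since $\cM\cup\{\infty\}$ is a closed disk, a point $v=w-z'$ of $\cM$ near $\infty$ is joined to $\infty$ by an arc in this disk that stays near $\infty$. Move $v$ along the arc while moving $z'$ linearly to $z$.

Suppose that $n\ge1$ and $z\notin\cM_n$. Then $U'$ misses $\cA_n$ for small $\epsilon'$, because $\cM_n$ is closed.

In the remaining case $z\notin\cE_n$, so $F_n(z)$ is connected. Let $O$ be the component of $\{(z',w)\in\cA_n\mid|z'-z|<\epsilon\}$ that contains $\{z\}\times F_n(z)$. It is open in $\cA_n$, path connected, and invariant under $w\mapsto w+2$. By compactness modulo this translation, $O$ contains the set
$$K=\{(z',w)\in\cA_n\mid|z'-z|\le\epsilon'\}$$
for some $\epsilon'>0$. Cover a compact fundamental set for $K$ by finitely many bounded, path connected, open subsets of $O$, and join each of them in $O$ to $\{z\}\times\del A_n(z)$. This shows that every point of $K$ is joined in $O$ to that line by a path of uniformly bounded diameter. Continue along $\{z\}\times\del A_n(z)$ to $(z,\infty)$, going to the right if $\Re w>0$ and to the left otherwise. The line is periodic, so along the whole path $|w|$ never drops more than a fixed amount below its initial value. The path lies in $U$ if $R'$ is large, and the claim is proved.

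Let $V$ be the union of $U'$ and those path components of $U\cap\{w\ne\infty\}$ that meet $U'$. These components are open, so $V$ is open. The paths in the claim lie in $V$, and the points of $U'$ with $w=\infty$ form a disk. So $V$ is path connected. \qed{good}

\subsection{The closure of $\cN$}

\begin{lemma}\label{closure}
$\overline{\cN}=\bigcup_{n\ge1}(\del\cM)_n$.
\end{lemma}

{\bf Proof.} By (\ref{heights}) the unions are locally finite, so it is enough to show that $(\del\cM)_n$ is the closure of $\cM_n\cap\cE_n$. With $A$ and $B$ as before, $z\in(\del\cM)_n$ if and only if $\del A$ meets $\del B$.

Let $z\in\cM_n\cap\cE_n$. We saw in the proof of Proposition \ref{bad} that the components of $A\cap B$ are bounded, so $\del A\not\subset B$. The connected set $B$ meets both $A$ and its complement, so it meets $\del A$. Since $\del A$ is connected, it meets $\del B$.

Conversely let $z\in(\del\cM)_n$. Then $z\in\cM_n\cap\overline{\cE_n}$, and we may assume $z\notin\cE_n$. So $\del B\subset A$. The vertical extent of $\del B$ is $(2-h)/n$ and that of $\del A$ is $(2-h)/(n+1)$, so $\del B\not\subset\del A$. Thus $B$ meets the interior of $A$. By (\ref{coords}), $z$ is an interior point of $\cM_n$, and so it is a limit of points of $\cM_n\cap\cE_n$. \qed{closure}

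\begin{prop}\label{tame}
Let $z$ be an interior point of $\cM$ that is not in $\overline\cN$, and let $m$ be the number of $n\ge1$ with $z\in\cM_n$. Then $(z,\infty)$ has a neighborhood in $\cA$ homeomorphic to the product of $\reals^2$ with the open cone on $2m+1$ disjoint closed intervals.
\end{prop}

{\bf Proof.} For each of these $m$ values of $n$, Lemmas \ref{dichotomy} and \ref{closure} show that $F_n(z)$ is the closed strip between the disjoint lines $\del A_n(z)$ and $\del B_n(z)$. For the other $n\ge1$, the set $F_n(z')$ is empty for all $z'$ near $z$. Together with $\del F_0(z)$ we have $2m+1$ lines, and they project to disjoint essential Jordan curves in $\cx/2\integers$. By the Schoenflies theorem, a homeomorphism of this cylinder makes them horizontal. So near $\infty$ the fiber of $\cA$ over $z$ is a cone on $2m+1$ intervals.

Choose a bounded Lipschitz function $\phi:\cx\to\reals$ that equals $1$ on $\del F_0(z)$, equals $1/(n+1)$ on $\del A_n(z)$ and equals $1/n$ on $\del B_n(z)$, for our $m$ values of $n$. For $z'$ near $z$ the map $w\mapsto w+\phi(w)(z'-z)$ is a homeomorphism of $\chat$ that depends continuously on $z'$. It moves finite points a bounded distance and takes each of the lines to the corresponding line for $z'$. It therefore takes the fiber over $z$ to the fiber over $z'$. \qed{tame}

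\section{The punctured torus}
The model only describes $AH(\hat T)$ near interior points of Maskit slices, so we must account for the other points. Let $\cW\subset AH(\hat T)$ be the set of representations that, after a change of generators, equal $\sigma_z$ with $z\in\bigcup_{n\ge1}\cM_n$. The next proposition is essentially due to Ito \cite{Ito}. Its proof uses the re-marking argument of Kerckhoff and Thurston \cite{KT}.

\begin{prop}\label{unwrapped}
The set $\cW$ is closed, and $\nu^{-1}$ is a homeomorphism from $AH(\hat T)-\cW$ onto an open subset of $\bar\cT\times\bar\cT$.
\end{prop}

{\bf Proof.} We first show that if $\nu(x_j,y_j)\to\rho$ and $(x_j,y_j)$ tends to a point of $\Delta$, then $\rho\in\cW$. Change generators so that this point is $(\gamma,\gamma)$, and apply Theorem \ref{ito}. Adding the same constant to $k_j$ and $l_j$, we can arrange that $(p+1)k_j=pl_j$. With $m_j=k_j-l_j$ we then have
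$$x_j=\tau^{pm_j}x_j',\qquad y_j=\tau^{(p+1)m_j}y_j',$$
where $x_j'\to x\ne\gamma$ and $y_j'\to y\ne\gamma$. Since $x_j$ and $y_j$ tend to $\gamma$, we have $|m_j|\to\infty$ and $p\ne0,-1$.

Write $\nu(x,\gamma)=\sigma_u$ and $\nu(\gamma,y)=\sigma_{-v}$ with $u,v\in\cM$, and let $\rho_j=\nu(x_j',\tau^{m_j}y_j')$. By continuity of $\nu$, we have $\rho_j\to\sigma_u$ and $\tau^{-m_j}\rho_j\to\sigma_{-v}$ as conjugacy classes. Choose representatives so that the first limit holds for representations. On the subgroup $\langle b,a^{-1}ba\rangle$ the two sequences agree, and their limits agree and are non-elementary. So the second limit also holds without conjugating. Evaluating on $a$ gives $\rho_j(b)^{m_j}\to T_{u+v}$. Therefore
$$\rho=\lim\tau^{pm_j}\rho_j=\sigma_{(p+1)u+pv}.$$
The parameter is in $\cM_p$ if $p\ge1$ and in $-\cM_{-p-1}$ if $p\le-2$. In both cases $\rho\in\cW$.

Now let $\nu(x_j,y_j)\to\rho\notin\cW$. Every accumulation point of $(x_j,y_j)$ lies off $\Delta$, so it equals $\nu^{-1}(\rho)$ by Theorem \ref{minsky}. Thus $\nu^{-1}$ is continuous at $\rho$.

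It remains to see that $\cW$ is closed. The homeomorphism $\bar\cT-\{\gamma\}\to\cM$ is $\tau$-equivariant and takes $\reals$ into $\{\Im z\le2\}$. So the preimage of $\{\Im z\ge3\}$ lies in a horoball at $\gamma$. Let $H_\alpha$ be the image of this horoball under a mapping class taking $\gamma$ to the curve $\alpha$. Each point of $\cW$ has one end invariant equal to a curve $\alpha$ and the other in $H_\alpha$. Consider a convergent sequence in $\cW$. If $\alpha$ is constant along a subsequence, the limit is in $\cW$ because $\bigcup_{n\ge1}\cM_n$ is closed. Otherwise the spherical diameters of the horoballs tend to zero. The end invariants then accumulate on $\Delta$, and the limit is in $\cW$ by the first part of the proof. \qed{unwrapped}

We have now dealt with every point of $AH(\hat T)$.

\begin{theorem}\label{main}
Let $\rho\in AH(\hat T)$.
\begin{enumerate}
\item $AH(\hat T)$ fails to be locally connected at $\rho$ if and only if, after a change of generators, $\rho=\sigma_z$ with $z\in\cN$.
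\item The closure of the set of such points consists of the $\sigma_z$ with $z\in\bigcup_{n\ge1}(\del\cM)_n$ and their images under changes of generators.
\item Near any point outside this closure, $AH(\hat T)$ is either a 4-manifold with boundary or the product of $\reals^2$ with a cone on an odd number of disjoint intervals.
\end{enumerate}
\end{theorem}

{\bf Proof.} If $\rho\notin\cW$, then $AH(\hat T)$ is a manifold with boundary near $\rho$ by Proposition \ref{unwrapped}. If $\rho\in\cW$, we may assume that $\rho=\sigma_z$ with $z$ in the interior of $\cM$, so Theorem \ref{model} applies. Then (1) follows from Propositions \ref{bad} and \ref{good}, while (2) and (3) follow from Lemma \ref{closure} and Proposition \ref{tame}. \qed{main}

\begin{cor}\label{explicit}
\begin{enumerate}
\item $AH(\hat T)$ is not locally connected at $\sigma_z$ if $\Im z\ge55$. In particular it is not locally connected at any group with a parabolic curve that has length at most $1/9$ on a punctured torus in the conformal boundary.
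\item It is not locally connected at $\sigma_{iy}$ if $2+2\sqrt3\le y<6$.
\item It is locally connected at $\sigma_z$ if $z\in\cM$ and either $\Im z\le15/4$ or $6\le\Im z\le25/4$.
\end{enumerate}
\end{cor}

{\bf Proof.} Replacing $(u,v)$ by $(u+2,v-2)$ shows that $\cM_n$ is invariant under $T_2$. We use Lemma \ref{maskit} throughout.

(1) Take $u\in\cM$ with $\Im u=h$, and take $v=1+s+iy$ with $|s|\le1/n$ and $y\ge\sqrt3+1/(n\sqrt3)$. This shows that $\cM_n$ contains the half plane
$$\Im z\ge p_n=(n+1)h+n\sqrt3+1/\sqrt3.$$
Taking $u=iy$ with $y<2$, and any $v$ with $\Im v<h$, shows that $\cE_n$ contains the half plane
$$\Im z<q_n=2(n+1)+nh.$$
Since $h\le\sqrt3$, the difference $q_n-p_{n+1}=(n+1)(2-\sqrt3)-2h-1/\sqrt3$ is positive for $n\ge15$. So $\cN$ contains $\{\Im z\ge p_{15}\}$, and $p_{15}\le31\sqrt3+1/\sqrt3<55$.

Suppose that $\gamma$ has length $\ell$ on the punctured torus in the conformal boundary of $\sigma_z$. The invariant component of the domain of discontinuity lies in the strip $0<\Im\zeta<\Im z$, and its quotient by $T_2$ is an annulus of modulus $\pi/\ell$. Hence $\Im z\ge2\pi/\ell$, which exceeds $55$ if $\ell\le1/9$.

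(2) We have $iy+2=2(1+i\sqrt3)+i(y-2\sqrt3)\in\cM_1$ and $iy=2(iy/3)+iy/3\in\cE_1$.

(3) By (\ref{heights}), points in the first range lie in no $\cM_n$ with $n\ge1$. Points in the second range lie neither in $\cE_1$ nor in any $\cM_n$ with $n\ge2$. \qed{explicit}

{\bf Remark.} Punctured torus groups and four-times punctured sphere groups both extend uniquely to the fundamental group of the $(2,2,2,\infty)$-orbifold (see \cite[Chapter 2]{ASWY}). This identifies the two deformation spaces, so Theorem \ref{main} covers both surfaces with $d(S)=1$.

\section{Other deformation spaces}
We now assume that $d(S)\ge2$. Let $G=\pi_1(S)$, and let $\gamma$ be any curve, represented by $b\in G$. Let $R_\gamma\subset R(S)$ be the set where $\gamma$ is parabolic. Let $MP_\gamma$ be the set of geometrically finite points of $AH(S)$ whose only accidental cusp is $\gamma$. By Theorem \ref{interior} it is the interior of $AH(S)\cap R_\gamma$ in $R_\gamma$.

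\subsection{Slices}
The group $G$ acts on the tree dual to the lifts of $\gamma$. Let $v_1$ and $v_2$ be the ends of the edge fixed by $b$, and let $G_v$ be the stabilizer of a vertex $v$. If $\gamma$ is non-separating, choose $a\in G$ with $av_1=v_2$. Normalize $\sigma\in R_\gamma$ so that $\sigma(b)=T_2$. For $t\in\cx$ define $\sigma^t$ by
$$\sigma^t=\sigma\mbox{ on }G_{v_1},\qquad\sigma^t=T_t\sigma T_{-t}\mbox{ on }G_{v_2},\qquad\sigma^t(a)=T_t\sigma(a).$$
This is a holomorphic flow on $R_\gamma$, the {\em twist flow}. The same formulas with $\rho(b)$ in place of $T_t$ define the Dehn twist $\tau\rho$ of any representation $\rho$. Hence
\begin{equation}\label{remark}
\mbox{if $\rho_j\to\sigma$ and $\rho_j(b)^{k_j}\to T_t$, then $\tau^{k_j}\rho_j\to\sigma^t$.}
\end{equation}

We need a simple form of the Klein--Maskit combination theorems \cite{Maskit}.

\begin{lemma}\label{pingpong}
Let a group $\Gamma$ act on a tree whose vertices have valence at least three, and let $\rho:\Gamma\to PSL_2\cx$ be discrete and faithful on each vertex stabilizer. Suppose that open Jordan disks are assigned equivariantly to the oriented edges, so that opposite edges get the two sides of a Jordan curve and distinct edges with the same initial vertex get disjoint disks. Then $\rho$ is discrete and faithful.
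\end{lemma}

{\bf Proof.} The disks are nested along any oriented geodesic, so edges that point away from each other have disjoint disks. Fix three edges $e_1,e_2,e_3$ leaving a vertex $v$. If $\rho(g)$ is close to the identity, the disks of $e_i$ and $ge_i$ meet for each $i$. If $gv\ne v$, then for some $i$ neither $e_i$ nor $ge_i$ lies on $[v,gv]$, and these edges point away from each other. So $gv=v$, and then $g=1$. \qed{pingpong}

Let $\sigma\in MP_\gamma$. Each $\sigma(G_v)$ is quasifuchsian, so its limit set is a Jordan curve $C_v$. One side $D_v^+$ of $C_v$ is a component of the domain of discontinuity of $\sigma(G)$, and the $D_v^+$ are pairwise disjoint. Let $D_v^-$ be the other side. The curves $C_{v_1}$ and $C_{v_2}$ pass through $\infty$, are invariant under $T_2$, and lie in a horizontal strip. Replacing $b$ by $b^{-1}$ if necessary, we assume that $D^+_{v_1}$ is below $C_{v_1}$. Then $D^+_{v_2}$ is above $C_{v_2}$.

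For $\sigma^t$ we define $C_v(t)$ and $D_v^\pm(t)$ by keeping the sets for $v_1$, translating those for $v_2$ by $t$, and extending equivariantly. Each edge has a parabolic fixed point, which lies on the curves of its two ends. Distinct edges at one vertex have distinct parabolic points. We say that the disks of two distinct vertices {\em collide} if their closures share a point that is not the parabolic point of an edge joining the vertices. Let $\cL^\pm_\sigma$ be the set of $t$ for which no two of the disks $D_v^\pm(t)$ collide.

\begin{lemma}\label{slices}
\begin{enumerate}
\item The set $\{t\mid\sigma^t\in AH(S)\}$ is the disjoint union of $\cL_\sigma^+$ and $\cL_\sigma^-$, and $0\in\cL^+_\sigma$. The sign is locally constant on $\{(\sigma,t)\in MP_\gamma\times\cx\mid\sigma^t\in AH(S)\}$.
\item $\cL_\sigma^-$ contains a lower half plane.
\item $\cx-\cL_\sigma^-$ contains an upper half plane and is path connected.
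\end{enumerate}
\end{lemma}

{\bf Proof.} (1) If $t\in\cL^\pm_\sigma$, an element $g$ with $\sigma^t(g)$ close to the identity must fix $v_1$, and so is trivial. Thus $\sigma^t\in AH(S)$.

Conversely let $\sigma^t\in AH(S)$. In a Kleinian group without rank two cusps, the limit sets of two geometrically finite subgroups meet in the limit set of their intersection \cite{SS}. So the curves of adjacent vertices meet only in the parabolic point, and the curves of non-adjacent vertices are disjoint. In particular $C_{v_2}+t$ is either above or below $C_{v_1}$, and this alternative is locally constant in $(\sigma,t)$. Take the sign $+$ in the first case and $-$ in the second. It is the unique sign for which adjacent disks do not collide. Along a geodesic in the tree each curve meets the previous one. By induction, the curve of a vertex at distance at least two from $v$ lies outside the closed disk of $v$. This holds with the two vertices exchanged as well, so their closed disks are disjoint.

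(2) In each $D_v^+$ choose disjoint round horodisks at the parabolic points of the edges at $v$, equivariantly. For $\sigma^t$, the horodisks at $\infty$ are a fixed lower half plane for $v_1$ and the translate by $t$ of an upper half plane for $v_2$. If $\Im t$ is very negative they can be shrunk until they are complementary. Then $\sigma^t\in AH(S)$ by Lemma \ref{pingpong}, and $C_{v_2}+t$ is below $C_{v_1}$.

(3) Let $Z_m$ be the set of $t$ for which two disks $D^-_v(t)$ at distance $m$ in the tree collide. Then $\cx-\cL_\sigma^-=\bigcup Z_m$. Let $D_i$ be the closure of $D^-_{v_i}$ in $\cx$. The set $Z_1=\{x-x'\mid x\in D_1,\ x'\in D_2\}$ is path connected and contains an upper half plane. So it suffices to join each $t_0\in Z_m-Z_{m-1}$, $m\ge2$, to $Z_{m-1}\cup Z_1$ by a path in $Z_m$.

Let $u_0,\dots,u_m$ be a geodesic whose end disks have a common point $x$ in their closures at $t_0$. Since $t_0\notin Z_{m-1}$, the point $x$ is not the parabolic point of the first or the last edge. We may assume that $(u_{m-1},u_m)=(v_1,v_2)$, as the opposite order is symmetric. Carrying $x$ along with the disk of $u_0$ gives a rational function $x(t)$.

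The coordinates in which the two ends of an edge are stationary differ by $T_{\pm t}$, once the parabolic point of the edge is placed at $\infty$. So as $t\to\infty$, a point that stays away from this parabolic point as seen from one end tends to it as seen from the other. Applying this along the geodesic, we find that $x(t)$ tends to the parabolic point of $[u_{m-2},u_{m-1}]$, which is finite.

The rational map $\phi(t)=x(t)-t$ is therefore non-constant, fixes $\infty$, and has $\phi(t_0)\in D_2$. Take a path in $D_2$ from $\phi(t_0)$ to $\infty$ that ends in a downward vertical ray, and lift it under $\phi$ starting at $t_0$. The finite points of the lift lie in $Z_m$. If the lift ends at a finite point, then $x(t)=\infty$ there, so that point is in $Z_{m-1}$. Otherwise $t=-\phi(t)+O(1)$ near the end of the lift. Then $\Im t\to+\infty$, and the lift enters $Z_1$. \qed{slices}

\subsection{Islands}
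We say that $\sigma\in MP_\gamma$ {\em has an island} if there is a bounded open set $\Omega\subset\cx$ with the following two properties. First, $\sigma^t\notin AH(S)$ for all $t\in\del\Omega$. Second, $\sigma^w\in MP_\gamma$ for some $w\in\Omega\cap\cL_\sigma^-$. This is an open condition on $\sigma$.

The next proposition plays the role of Proposition \ref{bad}. As in \cite{Magid} and \cite{Ito2}, the complex length of $\gamma$ is used to separate components.

\begin{prop}\label{island}
If $\sigma$ has an island, every sufficiently small neighborhood of $\sigma$ in $AH(S)$ has infinitely many components.
\end{prop}

{\bf Proof.} Let $\hat N$ be obtained from $S\times[0,1]$ by drilling out $\gamma\times\{1/2\}$, pared along the punctures and the new torus. Its fundamental group is $\hat G=\langle G,c\mid[b,c]\rangle$. Extend $\sigma$ to $\hat G$ by $\hat\sigma(c)=T_w$.

The manifold $\hat N$ is homotopy equivalent to two copies of $S$ glued along the complement of an annulus about $\gamma$. So $\hat G$ is a graph of groups with two vertices and with one edge for each component of $S-\gamma$. On the vertex groups $\hat\sigma$ restricts to $\sigma$ and $\sigma^w$. In the Bass--Serre tree, assign the disks $D_v^+$ to the edges leaving the first vertex and the disks $D_v^-(w)$ to the edges leaving the second, and extend equivariantly. Since $0\in\cL_\sigma^+$ and $w\in\cL^-_\sigma$, Lemma \ref{pingpong} shows that $\hat\sigma$ is discrete and faithful. The same argument applies to all nearby pairs $(\sigma,w)$, so $\hat\sigma$ is geometrically finite by Theorem \ref{interior}.

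The group $G$ maps isomorphically onto the quotient of $\hat G$ by the relation $c=b^k$. So Theorem \ref{filling} gives $\rho_k\in AH(S)$ with
$$\rho_k\to\sigma,\qquad\rho_k(b)^k\to T_w.$$

For $\rho$ in a small neighborhood $U$ of $\sigma$ in $AH(S)$, let $\lambda$ be the complex length of $\rho(b)$. We take it close to $0$, with $\Re\lambda>0$ unless $\rho(b)$ is parabolic. Then $\omega(\rho)=4\pi i/\lambda$ defines a continuous map $U\to\chat$ with $\omega(\sigma)=\infty$. After a conjugation close to the identity, $\rho(b)(\zeta)=e^\lambda\zeta+2$. If $\lambda\ne0$, and $t=2k-p\,\omega(\rho)$ with $k,p\in\integers$, then
\begin{equation}\label{power}
\rho(b)^k(\zeta)=e^{k\lambda}\zeta+2\,\frac{e^{k\lambda}-1}{e^\lambda-1}=e^{\lambda t/2}\zeta+2\,\frac{e^{\lambda t/2}-1}{e^\lambda-1}.
\end{equation}
This is close to $T_t$ when $t$ is bounded and $\lambda$ is small.

We can shrink $U$ so that no such number $t$ lies on $\del\Omega$. For otherwise (\ref{remark}) would exhibit some $\sigma^t$ with $t\in\del\Omega$ as a limit of points of $AH(S)$. It follows that for $p\ne0$ the set
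$$U_{k,p}=\{\rho\in U\mid2k-p\,\omega(\rho)\in\Omega\}$$
is open and closed in $U$. It does not contain $\sigma$.

For large $k$ the element $\rho_k(b)$ is loxodromic, and its complex length satisfies $e^{k\lambda_k}\to1$. Choose integers $p_k$ with $k\lambda_k-2\pi ip_k\to0$. By (\ref{power}) we have $2k-p_k\,\omega(\rho_k)\to w$. Hence $p_k\ne0$ and $\rho_k\in U_{k,p_k}$ for large $k$. As $\rho_j\to\sigma$, each $U_{k,p_k}$ contains only finitely many $\rho_j$. The proposition follows. \qed{island}

\subsection{Opening cusps}
For a curve $\alpha$ let $f_\alpha(\rho)=\tr^2\rho(\alpha)-4$. If $f_\alpha(\rho)\in[-4,0)$, then $\rho(\alpha)$ is elliptic and $\rho\notin AH(S)$. In this subsection $\rho\in AH(S)$ is geometrically finite, with accidental cusps $\alpha_1,\dots,\alpha_m$. The two lemmas are of a familiar kind, and we include proofs of the versions we need. The first uses Eichler integrals as in \cite{SulCusps}. For general stability theorems related to the second, see \cite{Weisman}.

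\begin{lemma}\label{independent}
The differentials of $f_{\alpha_1},\dots,f_{\alpha_m}$ on $R(S)$ are linearly independent at $\rho$.
\end{lemma}

{\bf Proof.} Conjugate $\Gamma=\rho(G)$ so that $\infty$ is in the domain of discontinuity. At each parabolic fixed point choose two tangent round disks in the domain of discontinuity. We do this equivariantly, so that the disks are pairwise disjoint and miss a neighborhood of $\infty$.

Let $Q$ be the orbit of the fixed point of $\alpha_i$. For $q\in Q$ define $r_q$, up to sign, by requiring that the stabilizer of $q$ act on the coordinate $r_q/(\zeta-q)$ as the group of integer translations. Then $r_{gq}^2=g'(q)^2r_q^2$ for $g\in\Gamma$. In this coordinate the two disks at $q$ are the half planes outside a strip that contains $0$ and whose width does not depend on $q$. So their diameters in the $\zeta$-plane are at least a constant times $|r_q|$. Comparing areas gives $\sum|r_q|^2<\infty$.

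It follows that
$$F=\sum_{q\in Q}\frac{r_q^2}{\zeta-q}\,\frac{\del}{\del\zeta}$$
is a holomorphic vector field on the domain of discontinuity. The pullback by $g$ of the term for $gq$ differs from the term for $q$ by a vector field that is holomorphic on $\chat$. So $u(g)=g^*F-F$ is a cocycle with values in $sl_2\cx$.

Let $g\in\Gamma$ be parabolic with fixed point $x$. In the coordinate $\xi=1/(\zeta-x)$ it is a translation $\xi\mapsto\xi+s$. Put $r_x=0$ if $x\notin Q$. By dominated convergence, $F=-(r_x^2+o(1))\,\xi^3\,\del/\del\xi$ as $\xi\to\infty$ non-tangentially in one of the disks at $x$. By Cauchy's estimate, the coefficient of $\xi^2$ in the quadratic polynomial $u(g)$ is $-3sr_x^2$. The derivative of $\tr g$ in the direction $u$ is a non-zero multiple of this coefficient. So $u$ is tangent to $R(S)$, and $df_{\alpha_j}(u)\ne0$ exactly when $j=i$. \qed{independent}

\begin{lemma}\label{sector}
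Let $\theta<\pi$. If $\rho'\in R(S)$ is close enough to $\rho$, and each $f_{\alpha_i}(\rho')$ either is zero or has argument in $[-\theta,\theta]$, then $\rho'\in AH(S)$.
\end{lemma}

{\bf Proof.} Let $\rho_j\to\rho$ be representations satisfying the condition. Choose a $\rho$-invariant family of disjoint open horoballs at the parabolic points. Let $K$ be the part of the convex hull of the limit set outside them, and fix $o\in K$. There is an $r$ such that $K$ lies within distance $r$ of the orbit of $o$. Let $P\subset G$ be the union of the stabilizers of finitely many horoballs, one from each orbit.

Let $g$ be either generator of one of these stabilizers, and normalize so that $\rho(g)=T_2$. After conjugations tending to the identity, $\rho_j(g)(\zeta)=e^{\lambda_j}\zeta+2$, where $\Re\lambda_j\ge\kappa|\lambda_j|$ for a fixed $\kappa>0$. For $k>0$ we have $|e^{k\lambda_j}-1|\ge k\kappa|\lambda_j|$. By the first formula in (\ref{power}), or directly if $\lambda_j=0$, the point $\rho_j(g)^ko$ tends to the fixed point of $\rho(g)$ as $j,k\to\infty$. It follows that for any finite set $E\subset G$,
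\begin{equation}\label{uniform}
\rho_j(s)o\to\rho(s)o\quad\mbox{in the closed ball $\hthree\cup\chat$, uniformly for $s\in EPE$.}
\end{equation}

Fix $L$ large compared with $r$, and let $g\in G$ satisfy $d(o,\rho(g)o)\ge L$. In the intersection of $K$ with the segment $[o,\rho(g)o]$, take a maximal $L$-separated set that contains the endpoints. List it in order as $x_0,\dots,x_q$. Choose $g_i\in G$ with $d(x_i,\rho(g_i)o)\le r$, where $g_0=1$ and $g_q=g$, and put $s_i=g_{i-1}^{-1}g_i$. The part of $[x_{i-1},x_i]$ at distance at least $L$ from both ends is empty or lies in one horoball. Only finitely many horoballs come within $L+r$ of $o$. So $s_i^{\pm1}\in EPE$ for a finite set $E$ that does not depend on $g$. In terms of the Gromov product at $o$, we also have
$$d(o,\rho(s_i)o)\ge L-2r,\qquad\left(\rho(s_i^{-1})o\,|\,\rho(s_{i+1})o\right)_o\le3r.$$

Distance from $o$ and the Gromov product extend continuously to the closed ball, with values in $[0,\infty]$. By (\ref{uniform}), for large $j$ the same inequalities hold for $\rho_j$ up to an error of one, for all $g$ at once. The broken geodesic through the points $\rho_j(g_i)o$ then has long segments and bounded Gromov products at its corners. It is therefore a quasigeodesic, and $d(o,\rho_j(g)o)\ge1$. Only finitely many non-trivial $g$ remain, and for these $\rho_j(g)$ stays away from the identity. So $\rho_j$ is discrete and faithful for large $j$. \qed{sector}

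\subsection{Double cusps}
A {\em double cusp} is a geometrically finite point of $AH(S)$ whose accidental cusps are $\gamma$ and two distinct, disjoint curves $\delta$ and $\delta'$, both of which cross $\gamma$.

\begin{lemma}\label{approx}
For every $\sigma\in MP_\gamma$ there is a $t\in\cL_\sigma^-$ such that $\sigma^t$ is a limit of double cusps.
\end{lemma}

{\bf Proof.} By Lemma \ref{slices} the set $\cL_\sigma^-$ is closed and its boundary is uncountable. If $\sigma(g)$ is loxodromic, the polynomial $\tr^2\sigma^t(g)-4$ has finitely many roots. So there is a $t\in\del\cL_\sigma^-$ for which $\gamma$ is the only accidental cusp of $\sigma^t$. Since $t$ is a boundary point, $\sigma^t\notin MP_\gamma$. The ends on the side of the cusp $\gamma$ are geometrically finite, because the vertex groups are quasifuchsian. So the opposite end is degenerate. Its ending lamination is minimal and fills $S$. Let $\mu$ be a measured lamination with this support.

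Choose curves $\delta_j$ that converge projectively to $\mu$. Since $d(S)\ge2$, there are curves $\delta_j'\ne\delta_j$ disjoint from $\delta_j$. Any projective limit of the $\delta_j'$ has the same support as $\mu$, so both curves cross $\gamma$ for large $j$. Thurston's hyperbolization theorem and the Ahlfors--Bers parameterization give a double cusp $\rho_j$ with cusps $\gamma,\delta_j,\delta_j'$ and with the same conformal boundary as $\sigma^t$ on the side of $\gamma$.

The curves $\gamma$ and $\delta_j$ have length zero in $\rho_j$, and $\gamma$ and $\mu$ bind $S$. So a subsequence converges, by Thurston's double limit theorem \cite{Th}. As in a Bers slice, the fixed surfaces persist in the conformal boundary of the limit, on the same side. By continuity of length \cite{Brock}, $\mu$ has length zero in the limit, so its support is the ending lamination of the other end. The limit thus has the same end invariants as $\sigma^t$. By the ending lamination theorem \cite{BCM} it equals $\sigma^t$. \qed{approx}

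Let $X_\alpha$ be the vector field on $R_\alpha$ that generates the twist flow along $\alpha$.

\begin{lemma}\label{directions}
Every double cusp is a limit of double cusps, with the same curves $\delta$ and $\delta'$, at which the complex numbers $X_\gamma f_\delta$ and $X_\gamma f_{\delta'}$ are linearly independent over $\reals$.
\end{lemma}

{\bf Proof.} We work near the given double cusp. By Lemma \ref{independent}, $Y=\{f_\delta=f_{\delta'}=0\}$ is a manifold on which $f_\gamma$ is a submersion. Its zero set $Z\subset Y$ has dimension $2d(S)-3\ge1$, and by Theorem \ref{interior} it consists of double cusps. Suppose that the lemma fails. A real-valued holomorphic function is locally constant, so there are constants $(c,c')\ne(0,0)$ with
$$cX_\gamma f_\delta+c'X_\gamma f_{\delta'}=0$$
on a non-empty open subset of $Z$.

Suppose that two curves $\alpha$ and $\beta$ are both parabolic. At a crossing $p$ with sign $\epsilon_p$, write their holonomies based at $p$ as $I+2N_{\alpha,p}$ and $I+2N_{\beta,p}$, with the $N$'s nilpotent. The twist flow along $\alpha$ inserts $\exp(\epsilon_ptN_{\alpha,p})$ into the holonomy of $\beta$ at each crossing, up to an overall choice of sign. Differentiating gives Goldman's formula \cite{Goldman}
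$$X_\alpha f_\beta=\pm8\sum_p\epsilon_p\tr(N_{\alpha,p}N_{\beta,p}).$$
So $X_\alpha f_\beta=\pm X_\beta f_\alpha$, with a sign that depends only on orientation conventions.

After changing the signs of $c$ and $c'$ if necessary, the vector field $X=cX_\delta+c'X_{\delta'}$ on $Y$ therefore satisfies $Xf_\gamma=0$ on our open subset of $Z$. It is thus tangent to $Z$ there, and $f_\gamma$ vanishes for small time along its orbit through a point of that subset.

This orbit is obtained by twisting along $\delta$ and $\delta'$ at once. At time $s$ the trace of $\gamma$ is
$$\pm\tr(T_{c_1s}\,g_1\cdots T_{c_qs}\,g_q).$$
Here $q\ge1$ counts the crossings of $\gamma$ with those of $\delta,\delta'$ that have a non-zero coefficient, and each $c_i$ is non-zero. The matrix $g_i$ changes coordinates between two consecutive lifts of these curves along a lift of $\gamma$. Distinct lifts have distinct parabolic fixed points, because the starting representation is discrete and faithful. So $g_i$ does not fix $\infty$, and its lower left entry is not zero. The coefficient of $s^q$ is, up to sign, the product of these entries and the $c_i$. Hence the trace is a non-constant polynomial in $s$, a contradiction. \qed{directions}

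\begin{prop}\label{islandsdense}
The representations that have an island are dense in $MP_\gamma$.
\end{prop}

{\bf Proof.} Let $\cO\subset MP_\gamma$ be open and non-empty. Apply Lemmas \ref{approx} and \ref{directions} to a point of $\cO$, and flow the resulting double cusp back to $\cO$. Using (1) of Lemma \ref{slices}, we obtain $\sigma\in\cO$ and $t_0\in\cL_\sigma^-$ such that $\sigma^{t_0}$ is a double cusp and
$$f_\delta(\sigma^{t_0+s})=\kappa s+O(s^2),\qquad f_{\delta'}(\sigma^{t_0+s})=\kappa's+O(s^2),$$
where $\kappa$ and $\kappa'$ are linearly independent over $\reals$.

For small $\eta>0$, the local inverses of these two functions take $[-\eta,0]$ to arcs $I$ and $I'$ in the $t$-plane. The arcs leave $t_0$ in the distinct directions $-1/\kappa$ and $-1/\kappa'$. Away from $t_0$ they consist of representations with elliptic elements, so they meet $\cL_\sigma^-$ only at $t_0$. By (3) of Lemma \ref{slices} we can join their other endpoints by a path $I''$ in $\cx-\cL^-_\sigma$. Let $J$ be the closed path formed by $I$, $I''$ and $I'$.

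A small disk about $t_0$ misses $I''$ and is cut into two sectors by $I\cup I'$. Choose a point close to $t_0$ on the bisector of each sector. The winding numbers of $J$ about these two points differ by one, so the winding number about one of them, say $w$, is not zero. Along the bisectors the arguments of $f_\delta$ and $f_{\delta'}$ are bounded away from $\pi$. So by Lemma \ref{sector}, a neighborhood of $\sigma^w$ in $R_\gamma$ lies in $AH(S)$. Thus $\sigma^w\in MP_\gamma$. Also $w\in\cL_\sigma^-$, since $w$ is close to $t_0$.

By Lemma \ref{independent}, for small $\epsilon>0$ there is a $\sigma_*\in\cO$ with
$$f_\delta(\sigma_*^{t_0})=f_{\delta'}(\sigma_*^{t_0})=-\epsilon,$$
and $\sigma_*\to\sigma$ as $\epsilon\to0$. The local inverses for $\sigma_*$ take $[-\eta,-\epsilon]$ to two arcs that both start at $t_0$ and are close to $I$ and $I'$. Now every point of these arcs, including $t_0$, gives a representation with an elliptic element. For small $\epsilon$, a fixed compact neighborhood of $I''$ misses $\cL^-_{\sigma_*}$, because $AH(S)$ is closed and the sign is locally constant. So the two arcs close up to a path $J_*$ that is close to $J$ and misses $\cL^-_{\sigma_*}$ entirely. It still winds about $w$, and we still have $w\in\cL^-_{\sigma_*}$ and $\sigma_*^w\in MP_\gamma$.

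The points of $\cL^-_{\sigma_*}$ about which $J_*$ has non-zero winding number form a compact, relatively open subset of $\{t\mid\sigma_*^t\in AH(S)\}$. A small neighborhood $\Omega$ of this subset shows that $\sigma_*$ has an island. \qed{islandsdense}

\begin{theorem}\label{dense}
Suppose that $d(S)\ge2$. For every curve $\gamma$, the space $AH(S)$ fails to be locally connected at each point of an open, dense subset of $MP_\gamma$. The points where $AH(S)$ is not locally connected are dense in its boundary. Hence quasifuchsian space is the largest locally connected open subset of $AH(S)$.
\end{theorem}

{\bf Proof.} Having an island is an open condition, so the first statement follows from Propositions \ref{island} and \ref{islandsdense}. By Theorem \ref{interior}, the boundary of $AH(S)$ is the boundary of quasifuchsian space, and geometrically finite groups are dense in it. Each of these has an accidental cusp $\gamma$. It then lies in the closure of $MP_\gamma$, by the density theorem. \qed{dense}

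Theorem \ref{dense} finds the closure of the set where local connectivity fails, but not the set itself. The first case that it leaves open is the following.

\begin{question}
If $d(S)\ge2$, does $AH(S)$ fail to be locally connected at every point of $MP_\gamma$?
\end{question}

Islands alone cannot give a positive answer. Suppose that $S$ is a finite cover of $\hat T$ and that $\gamma$ is the full preimage of a curve. Then the slice through the restriction of $\sigma_z$ is a rescaled copy of $\cM\cup-\cM$, which has no bounded component.

\end{document}
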